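\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sw}{{\normalfont\textsc{SW}}}
\newcommand{\opt}{{\normalfont\textsc{Opt}}}
\newcommand{\alg}{{\normalfont\textsc{Alg}}}
\newcommand{\fopt}{{\normalfont\textsc{FracOpt}}}
\newcommand{\fval}{{\normalfont\textsc{FracVal}}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Open}{\operatorname{Open}}
\newcommand{\prices}{\mathbf{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{Pricing for Online Resource Allocation:\\ Arbitrary Markets and Subadditive Buyers}
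\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that static, anonymous bundle prices with booking limits are nearly as
powerful as arbitrary algorithms for Bayesian online resource allocation. Fix
any items, supplies, and family of desirable bundles. Suppose that online
algorithms can recover a $1/\alpha$ fraction of the fractional optimum from
single-minded buyers who arrive in a known order. Then a menu fixed in advance
is $O(\alpha\log 2\alpha)$-competitive for strategic buyers who have arbitrary
values over these bundles and arrive in adversarial order. This is a
meta-theorem of the kind asked for by Chawla, Miller, and Teng. We model booking
limits by worthless tokens that are packaged into the bundles. When items have
unit supply, the tokens can be dropped at the cost of another factor
$O(\log 2\alpha)$.

The same method yields a $(40+\eps)$-competitive pricing for subadditive buyers,
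for whom earlier constant-competitive pricings were dynamic and personalized.
For $n$ buyers who desire paths in a general graph it yields the ratio
$O(\log^2 n/\log\log n)$, which is optimal among all online algorithms. For
arbitrary values over bundles of size $d$, with $B$ copies of each item, it
yields $O(d^{1/B})$. Our results concern the existence of good pricings and not
their efficient computation.
\end{abstract}

\section{Introduction}

A seller holds a stock of items, and buyers with random values for bundles of
items show up one after another. Each buyer must be served before the next is
seen, and the seller wants to maximize expected social welfare. An unrestricted
online algorithm may ask a buyer for her values, trust the answer, and treat her
according to who she is and who is still to come. A shop does none of this. It
prints one price list and lets customers take what they like while stocks last.
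How much welfare does the shop give up?

For XOS valuations it gives up nothing in the worst case: Feldman, Gravin, and
Lucier~\cite{FGL15} showed that item prices attain the optimal competitive ratio
of $2$. With complements, item prices can lose a factor linear in the bundle
size. Chawla, Miller, and Teng~\cite{CMT19} showed that \emph{bundle} prices do
far better in two such settings. They match the best online algorithm up to a
constant when buyers desire intervals, and nearly match it for paths in trees.
That paper asks whether these results are instances of a meta-theorem, and
whether pricing can do well on general graphs, where the usual fractional
relaxation has a polynomial integrality gap.

Since then, online algorithms have pulled ahead of static prices. For
subadditive buyers there are constant-competitive
algorithms~\cite{CC23,MNP26,KMRS26}, whereas the guarantee published for static
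prices over $m$ items is $O(\log\log m)$~\cite{DKL20}. There are also
polylogarithmic algorithms for arbitrary downward-closed
constraints~\cite{Rub16,Zha26}. Algorithms can be converted into posted
prices~\cite{BHKKO24,CC23}, but the resulting prices are recomputed for each
buyer and depend on her identity and on the arrival order. Is that flexibility
needed?

\medskip
\noindent\parbox{0.97\textwidth}{\textbf{We show that in every market, static,
anonymous bundle prices with booking limits attain the best online ratio
$\alpha$ against the fractional optimum, up to a factor logarithmic in $\alpha$
and independent of the size of the market.}}
\medskip

Our mechanism is a menu of bundles and prices, fixed before anyone arrives.
Besides items, a bundle may contain \emph{tokens}, which are worthless goods
that the seller issues in limited numbers. A bundle stays on sale at its
original price until one of its components runs out. Tokens thus act as booking
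limits, ruling out certain combinations of sales in advance. The mechanism never
uses a buyer's identity or the number of past arrivals, and an offer that has
sold out never returns. Tokens are an addition to the model of~\cite{CMT19}, so
we also prove results for \emph{plain} pricings, which have none.

\subsection{Our results}

A \emph{market} specifies the items, their supplies, and the family $\cH$ of
bundles that buyers may desire. Intervals and paths are two examples. The
\emph{online ratio} $\alpha$ of a market is the best ratio against the
fractional optimum $\fopt$ that online algorithms can guarantee on its simplest
instances: buyers are single-minded, each has one possible non-zero value, the
order is known, and incentives are ignored. No pricing can guarantee more than
$\fopt/\alpha$. Our first main result nearly matches this bound on all
instances.

\begin{theorem}\label{thm:meta}
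In a market with online ratio $\alpha$, every instance admits a static,
anonymous bundle pricing with welfare at least
$\fopt/\big(8\alpha\ln(2e\alpha)\big)$.
\end{theorem}

In particular, pricing achieves a constant ratio against $\fopt$ in exactly
those families of markets in which online algorithms do.

Subadditive valuations are not described by a family of bundles, so
Theorem~\ref{thm:meta} says nothing useful about them. The method behind it does
apply, and gives our second main result.

\begin{theorem}\label{thm:subadd}
For subadditive buyers and every $\eps>0$, some static, anonymous bundle pricing
has welfare at least $\fopt/(40+\eps)$.
\end{theorem}

To our knowledge this is the first constant-competitive pricing for subadditive
buyers whose prices are either anonymous or fixed in advance.

Next we turn to general graphs. There $\alpha$ can be polynomially large, so we
compare directly with the offline optimum. The result holds for arbitrary
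valuations and supplies.

\begin{theorem}\label{thm:graphs}
Let $N=\max\{n,|\cH|,16\}$, where $n$ is the number of buyers. Every instance
admits a static, anonymous bundle pricing, with the same price on all offers,
whose competitive ratio is $O(\log^2N/\log\log N)$. For path preferences in
general graphs this is $O(\log^2 n/\log\log n)$, and no online algorithm has an
asymptotically better ratio.
\end{theorem}

We also obtain a tradeoff between supply and competitive ratio.

\begin{theorem}\label{thm:supply}
Suppose there are $m$ items with at least $B$ copies each, and all bundles in
$\cH$ have at most $d$ items. Then some static, anonymous bundle pricing has
competitive ratio $O\big(\min\{d^{1/B},\,m^{1/(B+1)}\}\big)$.
\end{theorem}

Fotakis, Platanos, and Tolias~\cite{FPT25} proved these ratios for single-minded
buyers, and the second also for routing, using menus that limit the number of
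sales of each offer. They gave lower bounds of $\Omega((d/\ln d)^{1/(B+1)})$ and
$\Omega((m/\ln m)^{1/(B+2)})$ for all online algorithms.
Theorem~\ref{thm:supply} allows buyers to substitute between bundles in
arbitrary ways.

Finally, in the standard combinatorial auction with one copy of each item,
tokens can be dispensed with.

\begin{theorem}\label{thm:plain}
If every item has one copy, then every instance admits
\begin{enumerate}
\item[(a)] a plain pricing with welfare at least $\fopt/O(\alpha\log^2 2\alpha)$;
\item[(b)] a plain pricing with competitive ratio $O(\log^4N/\log\log N)$, which
improves to $O(\log^3N/\log\log N)$ when buyers are single-minded.
\end{enumerate}
\end{theorem}

Section~\ref{sec:core} develops the common tool. Theorems~\ref{thm:meta}
and~\ref{thm:supply} are proved in Section~\ref{sec:meta},
Theorem~\ref{thm:subadd} in Section~\ref{sec:subadd}, the upper bound of
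Theorem~\ref{thm:graphs} in Section~\ref{sec:graphs}, and
Theorem~\ref{thm:plain} in Section~\ref{sec:plain}. Lower bounds appear in
Section~\ref{sec:lb}, and two routine proofs are deferred to
Section~\ref{sec:deferred}.

\subsection{Related work and our techniques}

The standard analysis of posted prices splits welfare into revenue and
utility~\cite{KW12,FGL15,DFKL17}. It needs the following property: whatever has
been sold, either the revenue is already large, or the remaining offers promise
large utility. The word ``whatever'' is the difficulty. An algorithm controls
which bundles it hands out. An anonymous menu does not, since a buyer may take a
bundle meant for someone else, and a few such purchases may block everything of
value. Earlier work secures the property through explicit prices tailored to the
setting.

We use very simple prices and secure the property by elimination. We start by
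allowing every combination of sales. While some allowed combination violates the
property, we forbid it together with its supersets. This may create new
violations, and the danger is that nothing survives. Our key observation is that
a total collapse leaves a strong certificate. Every set of offers then has a
cheap \emph{kernel}, namely its first forbidden subset, and the rest of the set
lies in a \emph{container} of small utility that depends only on the kernel.
Moreover, removing an element outside the kernel does not change the kernel.

Objects of this kind are familiar from the container
method~\cite{KW82,BMS15,ST15} and from stable sample compression~\cite{BHMZ20},
and we refute the certificate with tools from those areas. A union bound over
kernels gives Theorem~\ref{thm:graphs}. A leave-one-out count, in the spirit of
the sampling lemma of G\"artner and Welzl~\cite{GW01}, gives a bound that does
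not depend on the size of the instance. For plain pricings we replace
elimination by a weighted form of the Kleitman--Winston algorithm~\cite{KW82}.

The leave-one-out count needs a valuable random allocation in which no offer is
too likely to appear, even conditioned on all the others. This is the condition
by which Aminian, Niazadeh, and Nuti~\cite{ANN26} characterize stationary online
contention resolution schemes. They construct such distributions by entropy
maximization for several constraint families, and implement them by a policy
that maintains and resamples a simulated state. We show that every such
distribution yields a fixed menu. To obtain one from an arbitrary online
algorithm we use an entropy-regularized dynamic program~\cite{ZBD10}, with the
temperature of each step equal to the value at stake. For subadditive buyers we
obtain one from the random scores and sampled thresholds of Correa and
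Cristi~\cite{CC23}. As in~\cite{MNP26}, the scores are attached to a fractional
solution, and as in~\cite{FFGL13}, the analysis lets a bidder imitate her
competition.

\paragraph{Discussion and open questions.}
Our menus may use exponentially many tokens, and we do not know when a compact
or efficiently computable menu exists. We leave open whether
Theorem~\ref{thm:subadd} holds for plain pricings, and whether
Theorem~\ref{thm:plain} extends to larger supplies. The logarithmic loss in our
reduction is nearly tight instance by instance (Theorem~\ref{thm:lb-log}), but
it may be avoidable in Theorem~\ref{thm:meta}. We do not address the remaining
question in the introduction of~\cite{CMT19}, about ratios of $1+\eps$ under
large supply.

\paragraph{Other related work.}
Fixed thresholds combined with a fixed downward-closed restriction on the
accepted set were introduced by Feldman, Svensson, and Zenklusen~\cite{FSZ21},
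who constructed them for matroids, matchings, and knapsacks. Tokens express
exactly such a restriction. Fixed thresholds alone lose a super-constant factor
already for matroids~\cite{FSZ21,CGKM20}. Lee and Singla~\cite{LS18} showed that
ratios against the fractional optimum are dual to online contention resolution.
For general downward-closed constraints, Rubinstein~\cite{Rub16} gave an
$O(\log^2n)$-competitive algorithm, Rubinstein and Singla~\cite{RS26} gave a
nearly matching lower bound, and Zhang~\cite{Zha26} established the tight ratio
$\Theta(\log^2n/\log\log n)$. The contribution of Theorem~\ref{thm:graphs} is
that a single posted price attains this ratio, even for multi-minded buyers. For
bundles of size $d$, item prices achieve the ratio $d+1$~\cite{CCFPW22}.

\section{Model and definitions}\label{sec:model}

There are $n$ buyers and a set $T$ of $m$ items. Item $t$ has $B_t\ge1$ copies,
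and $B=\min_tB_t$. Buyer $i$ has a monotone valuation
$v_i:2^T\to\mathbb{R}_{\ge0}$ with $v_i(\emptyset)=0$. Valuations are drawn
independently from known distributions with finite support, and
$q_{i,v}=\Pr[v_i=v]$. We write $\opt$ for the expected optimal welfare in
hindsight, and assume $\opt>0$. We abbreviate $S\cup\{a\}$ and $S\setminus\{a\}$
to $S+a$ and $S-a$, write $z^+=\max\{z,0\}$, and take the maximum of an empty
set to be $0$.

\paragraph{Markets and jobs.}
A \emph{market} consists of $T$, the supplies, and a family $\cH$ of non-empty
bundles. In an instance of the market, every valuation satisfies
$v(S)=\max\{v(A):A\in\cH,\ A\subseteq S\}$. Taking $\cH$ to be all non-empty
bundles allows arbitrary valuations. A valuation is \emph{single-minded} if it
is constant on the supersets of one bundle and zero elsewhere. It is
\emph{subadditive} if $v(S\cup S')\le v(S)+v(S')$ for all $S,S'$. Under
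\emph{path preferences}, the items are the edges of a graph, each buyer is
single-minded for a fixed and known path, and $\cH$ consists of these paths.

Following~\cite{CMT19}, a \emph{job} is a triple $j=(i,v,A)$ with $q_{i,v}>0$,
$A\in\cH$, and $v(A)>0$. Its \emph{owner} is $(i,v)$, and we write $A_j=A$,
$v^j=v$, and $v_j=v(A)$. A collection of bundles, or of jobs, is \emph{packable}
if each item $t$ occurs in at most $B_t$ of its members.

\paragraph{Bundle pricings.}
A \emph{static, anonymous bundle pricing} $\prices$, or pricing for short,
consists of finitely many tokens, each with a supply, and a finite menu of
offers. An offer is a set of items and tokens together with a price. Tokens have
no value and no cost. A pricing without tokens is \emph{plain}.

An arriving buyer purchases a utility-maximizing collection of offers that can
be filled from the remaining stock. Our proofs apply equally if she is limited
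to one offer. An adversary decides who arrives next and breaks ties. It knows
the pricing and the whole past, but not the valuations of buyers who have yet to
arrive. We write $\sw(\prices)$ for the expected welfare against the worst such
adversary. The competitive ratio is $\opt/\sw(\prices)$.

\paragraph{A fractional relaxation.}
A vector $x\ge0$ indexed by jobs is a \emph{fractional allocation} if
\[
\sum_{j:\,t\in A_j}x_j\le B_t\quad\text{for all }t,
\qquad\qquad
\sum_{j\text{ owned by }(i,v)}x_j\le q_{i,v}\quad\text{for all }(i,v).
\]
Let $\fval(x)=\sum_jv_jx_j$, and let $\fopt$ be its maximum. The probabilities
with which the offline optimum allocates the jobs form a fractional allocation,
so $\fopt\ge\opt$.

\paragraph{The online ratio.}
In a \emph{Bernoulli instance}, each buyer is single-minded for a known bundle
of $\cH$. With a known probability she is \emph{present} and has a known value,
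and otherwise her value is zero. The arrival order is fixed and known. The
\emph{online ratio} $\alpha\ge 1$ of a market is the supremum, over its
Bernoulli instances, of $\fopt$ divided by the expected welfare of the best
online algorithm.

\section{From Random Allocations to Bundle Pricings}\label{sec:core}

In this section we take the prices as given and design the tokens. We first
state a condition on the allowed combinations of sales that guarantees high
welfare. We then describe what happens when the condition cannot be met, and
show that a suitable random allocation rules this out.

\subsection{Safe families}

Let $\cL$ be a finite set of \emph{listings}. Listing $\ell$ has a bundle
$A_\ell$ and a price $p_\ell\ge0$, and will be sold at most once. It is either
\emph{whole}, in which case its only \emph{version} is $A_\ell$, or
\emph{divisible}, in which case every subset of $A_\ell$ is a version. All
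versions cost $p_\ell$. For $W\subseteq\cL$, let $p(W)=\sum_{\ell\in W}p_\ell$
and
\[
\Out(W)=\{t:\ t\in A_\ell\text{ for at least }B_t\text{ listings }\ell\in W\}.
\]
After the listings in $W$ are sold, every item outside $\Out(W)$ is still in
stock. For a valuation $v$ and sets $W,C\subseteq\cL$, define
\begin{align*}
u_\ell(v,W)&=\max\big\{(v(A)-p_\ell)^+:\ A\text{ is a version of }\ell,\
 A\cap\Out(W)=\emptyset\big\},\\
\Phi(W,C)&=p(W)+\sum_i\E_{v_i}\Big[\max_{\ell\in C}u_\ell(v_i,W)\Big].
\end{align*}
Thus $\Phi$ adds the revenue from $W$ to the utility promised by $C$. Note that
$u_\ell(v,W)$ is non-increasing in $W$. For a downward-closed family
$\cG\subseteq2^\cL$, let $\Open_\cG(W)=\{\ell\notin W:W+\ell\in\cG\}$.

\begin{definition}
A non-empty downward-closed family $\cG\subseteq 2^\cL$ is \emph{$\tau$-safe} if
$\Phi(W,\Open_\cG(W))\ge\tau$ for every $W\in\cG$.
\end{definition}

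\begin{lemma}\label{lem:safe}
If there is a $\tau$-safe family, then there is a pricing $\prices$ with
$\sw(\prices)\ge\tau$.
\end{lemma}

\begin{proof}
Let $\cG$ be $\tau$-safe. Issue a token with supply $1$ for each listing, and a
token with supply $|Q|-1$ for each minimal set $Q\notin\cG$. Offer each version
of $\ell$ at price $p_\ell$, packaged with the token of $\ell$ and the tokens of
all $Q\ni\ell$. The tokens suffice for a collection of offers exactly when these
come from distinct listings that form a member of $\cG$.

Let $W_i$ be the set of listings sold before buyer $i$ arrives, and let $W$ be
the set sold in the end. For $S\in\cG$ put
$f_i(S)=\E_{v_i}[\max_{\ell\in\Open_\cG(S)}u_\ell(v_i,S)]$. This function is
non-increasing, because $\cG$ is downward closed. Buyer $i$ may buy nothing, or
any version avoiding $\Out(W_i)$ of any listing in $\Open_\cG(W_i)$. Since $W_i$
is independent of $v_i$, her expected utility is at least
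$\E[f_i(W_i)]\ge\E[f_i(W)]$. Welfare is revenue plus utility, so its expectation
is at least
\[
\E\Big[p(W)+\sum_if_i(W)\Big]=\E\big[\Phi(W,\Open_\cG(W))\big]\ge\tau.\qedhere
\]
\end{proof}

\subsection{When there is no safe family}

\begin{definition}
A \emph{compression} of a downward-closed family $\cS\subseteq2^\cL$ assigns a
\emph{kernel} $K(S)$ to each $S\in\cS$, and a \emph{container}
$C(K)\subseteq\cL$ to each kernel $K$, such that for all $S\in\cS$:
\begin{enumerate}
\item[(C1)] $K(S)\subseteq S\subseteq K(S)\cup C(K(S))$;
\item[(C2)] $K(S-\ell)=K(S)$ for every $\ell\in S\setminus K(S)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:dichotomy}
If there is no $\tau$-safe family, then $2^\cL$ has a compression in which every
kernel $K$ satisfies $\Phi(K,C(K))<\tau$.
\end{lemma}

\begin{proof}
Let $\cG_1=2^\cL$. As long as the downward-closed family $\cG_k$ is non-empty,
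it has a member $W_k$ with $\Phi(W_k,\Open_{\cG_k}(W_k))<\tau$. Remove $W_k$ and
all its supersets to obtain $\cG_{k+1}$, which is again downward closed. The
sets $W_k$ are distinct, and the process ends with the empty family.

Every $S\subseteq\cL$ is eventually removed, so there is a least $k$ with
$W_k\subseteq S$. Define $K(S)=W_k$ and $C(W_k)=\Open_{\cG_k}(W_k)$. Minimality
of $k$ gives $S\in\cG_k$. Now let $\ell\in S\setminus W_k$. The set $W_k+\ell$
is contained in $S$ and hence lies in $\cG_k$, which proves (C1). The set
$S-\ell$ contains $W_k$ and no earlier $W_{k'}$, which proves (C2).
\end{proof}

\subsection{Dominated distributions}

\begin{definition}
Let $\lambda\in\mathbb{R}_{\ge0}^\cL$. A distribution $\mu$ over subsets of
$\cL$ is \emph{$\lambda$-dominated} if $\mu(S+\ell)\le\lambda_\ell\,\mu(S)$ for
all $S$ and all $\ell\notin S$.
\end{definition}

Equivalently, $\ell$ appears with probability at most
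$\lambda_\ell/(1+\lambda_\ell)$ conditioned on the rest of the set, as
in~\cite{ANN26}. The next lemma is the leave-one-out count.

\begin{lemma}\label{lem:loo}
Let $R$ be drawn from a $\lambda$-dominated distribution $\mu$ supported on a
downward-closed family $\cS$. Fix a compression of $\cS$ and write $K=K(R)$. For
any numbers $c_\ell\ge0$ and non-increasing set functions $g_\ell\ge0$,
\[
\E\sum_{\ell\in R}\min\{c_\ell,\ g_\ell(R-\ell)\}\ \le\
\E\Big[\sum_{\ell\in K}c_\ell+\sum_{\ell\in C(K)}\lambda_\ell\,g_\ell(K)\Big].
\]
\end{lemma}

\begin{proof}
The terms with $\ell\in K$ contribute at most $\sum_{\ell\in K}c_\ell$. For
$S\in\cS$, let $f(S,\ell)=g_\ell(K(S))$ if $\ell\in C(K(S))$, and $f(S,\ell)=0$
otherwise. If $\ell\in R\setminus K$, then (C1) and (C2) give
$f(R-\ell,\ell)=g_\ell(K)\ge g_\ell(R-\ell)$. The remaining terms therefore have
expectation at most
\[
\E\sum_{\ell\in R}f(R-\ell,\ell)
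=\sum_{S\in\cS}\sum_{\ell\notin S}\mu(S+\ell)f(S,\ell)
\le\sum_{S\in\cS}\mu(S)\sum_\ell\lambda_\ell f(S,\ell)
=\E\sum_{\ell\in C(K)}\lambda_\ell\,g_\ell(K).\qedhere
\]
\end{proof}

We can now state the main tool of the paper.

\begin{theorem}\label{thm:core}
Give each listing $\ell$ a weight $\lambda_\ell\ge0$ and an owner
$(i_\ell,v^\ell)$, so that the total weight owned by each pair $(i,v)$ is at
most $q_{i,v}$. For every $\lambda$-dominated distribution $\mu$ there is a
pricing $\prices$ with
\[
\sw(\prices)\ \ge\ \E_{R\sim\mu}\sum_{\ell\in R}
\min\big\{p_\ell,\ u_\ell(v^\ell,R-\ell)\big\}.
\]
\end{theorem}

\begin{proof}
Call the right-hand side $\tau$, and let $g_\ell(W)=u_\ell(v^\ell,W)$. A maximum
is at least a weighted average, so the condition on the weights gives
$\Phi(W,C)\ge p(W)+\sum_{\ell\in C}\lambda_\ell g_\ell(W)$ for all $W,C$.
Suppose there is no $\tau$-safe family. Apply Lemma~\ref{lem:loo}, with
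$c_\ell=p_\ell$, to the compression of Lemma~\ref{lem:dichotomy}. We obtain
$\tau\le\E[\Phi(K,C(K))]<\tau$, a contradiction. Lemma~\ref{lem:safe} now
supplies the pricing.
\end{proof}

\section{Bundle Pricing for Arbitrary Markets}\label{sec:meta}

In this section we prove Theorems~\ref{thm:meta} and~\ref{thm:supply}. Both
follow from a reduction that applies to one fractional allocation at a time.

Let $x\neq0$ be a fractional allocation. Number the jobs in its support
$1,\dots,s$ in any way such that $v_1\le\dots\le v_s$. The \emph{Bernoulli
instance of $x$} has a separate buyer for each such job $j$. She desires $A_j$
at value $v_j$ and is present with probability $a_j=x_j/(1+x_j)$. Note that
$x_j/2\le a_j\le x_j$. The buyers arrive in the order $1,\dots,s$. Let $\alg(x)$
be the best online welfare on this instance, and let
$\rho=\fval(x)/\alg(x)\ge1$.

\begin{theorem}\label{thm:reduction}
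There is a pricing $\prices$ for the original instance with
$\sw(\prices)\ge\alg(x)/(4\ln(e\rho))$.
\end{theorem}

\subsection{From online algorithms to dominated distributions}

\begin{lemma}\label{lem:soft}
There is an $x$-dominated distribution $\mu$ over packable sets of jobs with
\[
\E_{R\sim\mu}\sum_{j\in R}v_j\ \ge\ \frac{\fval(x)}{2\rho\ln(e\rho)}.
\]
\end{lemma}

The output of the optimal online algorithm need not be dominated, because its
later decisions can reveal its earlier ones. We therefore smooth the algorithm.
Step~1 defines the smoothed process, Step~2 shows that it is dominated, and
Step~3 bounds its value.

\subsubsection*{Step 1: Smoothing the dynamic program}

Let $\Psi_{s+1}\equiv0$. For $j\le s$ and packable
$S\subseteq\{1,\dots,j-1\}$, let $\Psi_j(S)=\Psi_{j+1}(S)$ if $S+j$ is not
packable, and otherwise let
\begin{equation}\label{eq:soft}
\Psi_j(S)=v_j\ln\Big(e^{\Psi_{j+1}(S)/v_j}+x_j\,e^{\Psi_{j+1}(S+j)/v_j}\Big).
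\end{equation}
Subsets of packable sets are packable, so by backward induction each $\Psi_j$ is
non-increasing in $S$.

The right-hand side of~\eqref{eq:soft} is at least $\Psi_{j+1}(S)$. Factoring
out $1+x_j$, and using concavity of the logarithm and $\ln(1+x_j)\ge a_j$, we
see that it is also at least
\[
(1-a_j)\,\Psi_{j+1}(S)+a_j\big(v_j+\Psi_{j+1}(S+j)\big).
\]
These are the two options in the dynamic program of the optimal online
algorithm: reject buyer $j$, or serve her if she is present. Backward induction
gives
\begin{equation}\label{eq:psi-alg}
\Psi_1(\emptyset)\ge\alg(x).
\end{equation}

Now build a random set $R$ by going through the jobs in order. Write
$R_{<j}=R\cap\{1,\dots,j-1\}$. If $R_{<j}+j$ is packable, add $j$ with
probability
\[
\pi_j=x_j\exp\Big(\frac{\Psi_{j+1}(R_{<j}+j)-\Psi_j(R_{<j})}{v_j}\Big),
\]
and otherwise put $\pi_j=0$. In both cases
$1-\pi_j=\exp\big((\Psi_{j+1}(R_{<j})-\Psi_j(R_{<j}))/v_j\big)$. Also
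$\pi_j\le x_j$, since $\Psi_{j+1}(S+j)\le\Psi_{j+1}(S)\le\Psi_j(S)$. Let $\mu$
be the distribution of $R$.

\subsubsection*{Step 2: Domination}

Multiplying the transition probabilities and regrouping the exponents, we find
that every packable $S$ satisfies
\[
\mu(S)=\Big(\prod_{j\in S}x_j\Big)\,
\exp\Big(-\frac{\Psi_1(\emptyset)}{v_1}
+\sum_{j=2}^s\Big(\frac1{v_{j-1}}-\frac1{v_j}\Big)\Psi_j(S_{<j})\Big).
\]
The coefficients $1/v_{j-1}-1/v_j$ are non-negative by our choice of order, so
the exponential factor is non-increasing in $S$. Sets that are not packable have
probability zero. Hence $\mu(S+j)\le x_j\mu(S)$ for all $S$ and $j\notin S$.

\subsubsection*{Step 3: Bounding the value}

Let $V=\fval(x)$ and $Y=\E\sum_{j\in R}v_j=\E\sum_jv_j\pi_j$, so that
$0<Y\le V$. The drop $\Psi_j(R_{<j})-\Psi_{j+1}(R_{<j+1})$ equals
$v_j\ln(x_j/\pi_j)$ if $j$ is added, and $-v_j\ln(1-\pi_j)$ if it is not. Since
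$-(1-\pi)\ln(1-\pi)\le\pi$, its expectation given $R_{<j}$ is at most
$v_j\pi_j\ln(ex_j/\pi_j)$, read as $0$ when $\pi_j=0$. Summing over $j$ and
applying the log-sum inequality,
\[
\Psi_1(\emptyset)\le\E\sum_jv_j\pi_j\ln\frac{ex_j}{\pi_j}\le Y\ln\frac{eV}{Y}.
\]
By~\eqref{eq:psi-alg}, the number $z=V/Y$ satisfies $z/\ln(ez)\le\rho$. The
function $z/\ln(ez)$ is increasing on $[1,\infty)$. At $z_0=2\rho\ln(e\rho)$ it
is at least $\rho$, because $2\ln(e\rho)\le e\rho$ implies
$\ln(ez_0)\le2\ln(e\rho)$. So $z\le z_0$, which proves Lemma~\ref{lem:soft}.\qed

\subsubsection*{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Turn each job $j$ in the support of $x$ into a whole listing with the same owner
and bundle, price $v_j/2$, and weight $x_j$. If $R$ is packable and $j\in R$,
then $A_j$ avoids $\Out(R-j)$, so $u_j(v^j,R-j)=v_j/2$. By
Theorem~\ref{thm:core} and Lemma~\ref{lem:soft}, some pricing has welfare at
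least $\fval(x)/(4\rho\ln(e\rho))=\alg(x)/(4\ln(e\rho))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:meta}]
Let $x$ be an optimal fractional allocation. Its Bernoulli instance belongs to
the same market and has the fractional allocation $(a_j)$, whose value is at
least $\fval(x)/2$. Hence $\rho\le2\alpha$, and Theorem~\ref{thm:reduction}
gives welfare at least
$\fopt/(4\rho\ln(e\rho))\ge\fopt/(8\alpha\ln(2e\alpha))$.
\end{proof}

\subsection{The large markets setting}

Many online algorithms first scale down or prune a fractional solution and then
serve a constant fraction of what is left. Applying
Theorem~\ref{thm:reduction} after the first stage loses only a constant factor.

\begin{proof}[Proof of Theorem~\ref{thm:supply}]
Let $x$ be optimal, fix $z\in(0,1/2]$, and consider the Bernoulli instance of
$y=(z/e)x$. The probability that at least $B_t$ present buyers desire item $t$
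is at most
\[
\frac1{B_t!}\Big(\sum_{j:\,t\in A_j}y_j\Big)^{B_t}
\le\frac{(zB_t/e)^{B_t}}{B_t!}\le z^{B_t}.
\]
Call $j$ \emph{light} if $\sum_{t\in A_j}z^{B_t}\le1/2$, and \emph{heavy}
otherwise. Consider the algorithm that serves every present light buyer who
fits. By a union bound over her items, applied to the other buyers, it serves
each present light buyer with probability at least $1/2$.

If $z=d^{-1/B}/2$, all jobs are light. If $z=m^{-1/(B+1)}/2$, then, since $kz^k$
is non-increasing over integers $k\ge1$,
\[
\sum_{j\text{ heavy}}y_j\le2\sum_jy_j\sum_{t\in A_j}z^{B_t}
\le\frac{2z}e\sum_tB_tz^{B_t}\le\frac2e\,mBz^{B+1}=\frac{B}{e2^B}<\frac12 .
\]
In this case the algorithm that serves only the first present heavy buyer serves
each present heavy buyer with probability at least $1/2$.

For either choice of $z$ we conclude that
$\alg(y)\ge\frac14\sum_ja_jv_j\ge\fval(y)/8$. Theorem~\ref{thm:reduction} now
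gives welfare $\Omega(\fval(y))=\Omega(z)\cdot\fopt$.
\end{proof}

\section{Bundle Pricing for Subadditive Buyers}\label{sec:subadd}

We now prove Theorem~\ref{thm:subadd}. Here the listings are divisible and $\mu$
is a product distribution, so the listings in $R$ may overlap. To use
Theorem~\ref{thm:core}, we need a typical listing to remain valuable after all
the other listings in $R$ have taken their items. We construct such listings
from scores, adapting~\cite{CC23}.

\subsubsection*{Step 1: Reducing to unit supply}

Regard the copies of each item as distinct items, and value a set of copies as
the set of underlying items. Valuations remain monotone and subadditive. The
fractional optimum does not decrease, since the weight of a job can be spread
evenly over all ways of choosing one copy of each of its items. A pricing can
tell copies apart by attaching to each its own token of supply one. We may
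therefore assume that $B_t=1$ for all $t$. Let $x$ be an optimal fractional
allocation and $V=\fval(x)$.

\subsubsection*{Step 2: Choosing scores}

Fix $\eta>0$ and an integer $b_{\max}>\max_jv_j/(5\eta)$. A \emph{score vector}
for job $j$ is a vector $b\in\{0,\dots,b_{\max}\}^T$ that vanishes outside
$A_j$. Write $|b|=\sum_tb_t$, and let $\cL$ be the set of all such pairs
$(j,b)$. For $R\subseteq\cL$, let $\bar R_t=\max\{b_t:(j,b)\in R\}$.

Suppose each job $j$ has a distribution $\sigma_j$ over its score vectors. Put
$\lambda_{(j,b)}=x_j\sigma_j(b)$, and let $\mu$ include each $\ell\in\cL$
independently with probability $\lambda_\ell/2$. Then $\mu$ is
$\lambda$-dominated, because $\lambda_\ell\le1$. With $G,R$ drawn independently
from $\mu$, define
\[
\varphi_j(S)=\min\Big\{\frac{v_j}5,\ \Big(v^j(S)-\frac{v_j}5\Big)^+\Big\},
\qquad
f_j(b)=\E\,\varphi_j\big(\{t:\ b_t>\bar G_t\ge\bar R_t\}\big).
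\]

\begin{lemma}\label{lem:scores}
The distributions $\sigma_j$ can be chosen so that
$\sum_{(j,b)}\lambda_{(j,b)}f_j(b)\ge V/20-\eta m$.
\end{lemma}

\begin{proof}
Call $f_j(b)-\eta|b|$ the payoff of $b$ for $j$. It is continuous in $\sigma$.
By Kakutani's fixed point theorem, we can choose $\sigma$ so that every
$\sigma_j$ is supported on vectors of maximum payoff. The zero vector has payoff
$0$, while a vector with an entry $b_{\max}$ has negative payoff. So all scores
that occur under $\mu$ are below $b_{\max}$.

Let $G,R,G',R'$ be independent draws from $\mu$. Define a random score vector
$b^j$ for job $j$ by $b^j_t=1+\max\{\bar G'_t,\bar R'_t\}$ for $t\in A_j$. Then
$\E f_j(b^j)=\E\varphi_j(S_1)$, where
\[
S_1=\big\{t\in A_j:\ \max\{\bar G'_t,\bar R'_t\}\ge\bar G_t\ge\bar R_t\big\}.
\]
Obtain $S_2$ from $S_1$ by exchanging $G$ and $R$. Obtain $S_3,S_4$ from
$S_1,S_2$ by exchanging $(G,R)$ and $(G',R')$. The four sets are identically
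distributed. They cover $A_j$: for each $t$, take a pair whose maximum does not
exceed that of the other pair, and put its two scores in non-increasing order.
Subadditivity gives $\sum_kv^j(S_k)\ge v_j$, and hence
\[
\sum_{k=1}^4\varphi_j(S_k)\ge
\min\Big\{\frac{v_j}5,\ \sum_{k=1}^4\Big(v^j(S_k)-\frac{v_j}5\Big)^+\Big\}
=\frac{v_j}5 .
\]
It follows that $\E f_j(b^j)\ge v_j/20$.

Next we bound the size of these vectors. Using the supply constraints, and then
bounding a maximum by a sum,
\[
\sum_jx_j\,\E|b^j|\le\sum_t\big(1+2\,\E\bar R_t\big)
\le m+\sum_{(j,b)}\lambda_{(j,b)}|b| .
\]
Each $\sigma_j$ has expected payoff at least that of $b^j$. Weighting by $x_j$
and summing gives
\[
\sum_{(j,b)}\lambda_{(j,b)}\big(f_j(b)-\eta|b|\big)\ \ge\
\frac V{20}-\eta m-\eta\sum_{(j,b)}\lambda_{(j,b)}|b| ,
\]
and the terms in $|b|$ cancel.
\end{proof}

\subsubsection*{Putting everything together}

Take $\sigma$ from Lemma~\ref{lem:scores}. Given $G\subseteq\cL$, turn each
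$\ell=(j,b)$ into a divisible listing with the owner of $j$, weight
$\lambda_\ell$, price $v_j/5$, and bundle $A_\ell=\{t:b_t>\bar G_t\}$. The
weights satisfy the hypothesis of Theorem~\ref{thm:core}. Since supplies are
one, $\Out(R)=\{t:\bar R_t>\bar G_t\}$, and so
\[
A_\ell\setminus\Out(R)=\{t:\ b_t>\bar G_t\ge\bar R_t\}.
\]
Theorem~\ref{thm:core} gives a pricing with welfare at least
\begin{align*}
\E_R\sum_{\ell=(j,b)\in R}\varphi_j\big(A_\ell\setminus\Out(R-\ell)\big)
&=\sum_{\ell=(j,b)}\frac{\lambda_\ell}2\,
  \E_R\,\varphi_j\big(A_\ell\setminus\Out(R-\ell)\big)\\
&\ge\sum_{\ell=(j,b)}\frac{\lambda_\ell}2\,
  \E_R\,\varphi_j\big(A_\ell\setminus\Out(R)\big).
\end{align*}
The equality holds because $R-\ell$ is independent of the event $\ell\in R$. The
average of the last expression over $G\sim\mu$ is
$\frac12\sum\lambda_{(j,b)}f_j(b)\ge V/40-\eta m/2$, and some fixed $G$ does at
least this well. Taking $\eta$ small proves Theorem~\ref{thm:subadd}.\qed

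\section{Bundle Pricing for General Graphs}\label{sec:graphs}

In this section we prove the upper bound of Theorem~\ref{thm:graphs}, without
using the fractional relaxation. Let $\beta=\ln N/\ln\ln N\ge1$.

The first step is a reduction to a single value, as in~\cite{Rub16}. For $w>0$,
let $r_w$ be the expectation of the largest number of buyers who can
simultaneously receive bundles worth at least $w$ to them.

\begin{lemma}\label{lem:bucket}
Either the plain pricing that offers only $T$, at price $2\opt$, has welfare at
least $\opt/8$, or there is $w>0$ with
$w\,r_w\ge\opt/(4\lceil\log_2 8n\rceil)$.
\end{lemma}

We may assume the second case. Fix such a $w$ and let $r=r_w>0$. For a valuation
$v$, let $D(v)\subseteq\cH$ be the set of inclusion-minimal bundles $A$ with
$v(A)\ge w$. For $\cC\subseteq\cH$, let
\[
M(\cC)=\sum_i\Pr[D(v_i)\cap\cC\ne\emptyset]
\]
be the expected number of buyers interested in $\cC$. The next lemma says that
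$r$ is small if all allocations are nearly covered by a few families in low
demand. Both lemmas are proved in Section~\ref{sec:deferred}.

\begin{lemma}\label{lem:union}
Let $k,\delta>0$. Suppose we are given at most $N^{3k}$ families
$\cC\subseteq\cH$, each with $M(\cC)\le\delta$. Suppose also that for every
packable list of at most $n$ bundles from $\cH$, one of these families contains
all but at most $k$ entries of the list. Then $r\le(4k+\delta)\beta$.
\end{lemma}

We will index the families by kernels. A set of at most $N^2$ listings has at
most $(N^2+1)^k\le N^{3k}$ subsets of size at most $k$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:graphs}]
Create $n$ whole listings for each bundle in $\cH$, all at price $w/2$. Let
$\delta=r/(6\beta)$ and $\tau=\delta w/2$. Suppose there is no $\tau$-safe
family, and take the compression of Lemma~\ref{lem:dichotomy}. For a kernel $K$,
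let
\[
\cC_K=\{A_\ell:\ \ell\in C(K),\ A_\ell\cap\Out(K)=\emptyset\}.
\]
Then $\tau>\Phi(K,C(K))\ge\frac w2\big(|K|+M(\cC_K)\big)$, so both $|K|$ and
$M(\cC_K)$ are less than $\delta$.

A packable list of at most $n$ bundles can be represented by a set $S$ of
listings. Let $K=K(S)$. Each $\ell\in S\setminus K$ lies in $C(K)$, and its
bundle avoids $\Out(K)$ because $K+\ell$ is packable. So $A_\ell\in\cC_K$.
Lemma~\ref{lem:union} with $k=\delta$ gives $r\le5\delta\beta<r$, a
contradiction. By Lemma~\ref{lem:safe}, some pricing has welfare at least
$\tau=wr/(12\beta)\ge\opt/O(\beta\log N)$.
\end{proof}

\section{Plain Pricings for Unit Supply}\label{sec:plain}

In this section every item has one copy, and we prove Theorem~\ref{thm:plain}.
All conflicts are now between pairs of bundles. This lets us extract a
compression from the weaker assumption that no \emph{plain} pricing is good.

\subsection{Compression from pairwise conflicts}

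Let $\cL$ consist of whole listings with non-empty bundles, and write their
prices as $p_\ell=w_\ell/2>0$. Let $\Gamma(\ell)$ be the set of listings whose
bundles meet $A_\ell$, including $\ell$ itself. A \emph{plan} for
$C\subseteq\cL$ sends each pair $(i,v)$, possibly at random, to at most one
listing $\ell\in C$ with $v(A_\ell)\ge w_\ell$. Fix a plan for every $C$. If
$\lambda^C_\ell$ is the expected number of buyers that it sends to $\ell$, let
$\Lambda_C(Q)=\sum_{\ell\in Q\cap C}\lambda^C_\ell w_\ell$.

\begin{lemma}\label{lem:pivot}
Let $\theta>0$, and suppose every plain pricing has welfare less than
$\theta/2$. Then every $C$ with $\Lambda_C(C)\ge\theta$ contains a \emph{pivot}
$\ell$ with
\[
\Lambda_C(\Gamma(\ell))>\frac{w_\ell}{\theta}\,\Lambda_C(C).
\]
In particular, $w_\ell<\theta$.
\end{lemma}

\begin{proof}
Suppose $C$ has no pivot, and offer its listings without tokens. Let $W$ be the
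set sold, with $w(W)=\sum_{\ell\in W}w_\ell$ and
$\Gamma(W)=\bigcup_{\ell\in W}\Gamma(\ell)$. If $W_i$ has been sold when buyer
$i$ arrives, then every listing in $C\setminus\Gamma(W_i)$ is available to her.
Following the plan to such a listing $\ell$ gives her utility at least
$w_\ell/2$. As in Lemma~\ref{lem:safe}, $W_i$ is independent of $v_i$ and
contained in $W$. The expected welfare is therefore at least
$\frac12\E[w(W)+\Lambda_C(C\setminus\Gamma(W))]$. Since there is no pivot,
\[
\Lambda_C(C\setminus\Gamma(W))\ge\Lambda_C(C)\big(1-w(W)/\theta\big)^+
\ge\theta-w(W).
\]
So the welfare is at least $\theta/2$, a contradiction.
\end{proof}

Under the hypothesis of the lemma, fix one pivot for each such $C$. Given a
packable set $S$ of listings, start from $K=\emptyset$ and $C=\cL$. While
$\Lambda_C(C)\ge\theta$, let $\ell$ be the pivot of $C$ and do the following:
\begin{itemize}
\item if $\ell\in S$, add $\ell$ to $K$ and remove $\Gamma(\ell)$ from $C$;
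\item otherwise, remove $\ell$ from $C$.
\end{itemize}
The final sets $K$ and $C$ define a compression of the packable sets. Indeed,
the bundles of $S$ are disjoint, so a member of $S$ leaves $C$ only by entering
$K$. This gives (C1). The run is the same for every input $S'$ with
$K\subseteq S'\subseteq S$. This gives (C2), and shows that $K$ determines $C$.
Every container satisfies $\Lambda_C(C)<\theta$. It remains to bound the
kernels.

\subsection{Bounding the kernels}

\begin{proof}[Proof of Theorem~\ref{thm:plain}(a)]
Let $x$ be optimal and $V=\fopt$. The listings are the jobs in the support of
$x$, with $w_j=v_j$. The plan for $C$ is $x$ restricted to $C$, so that
$\Lambda_C(C)=\sum_{j\in C}x_jv_j$. Put
\[
b=4\alpha\ln(2e\alpha),\qquad c=2(2+\ln b),\qquad\theta=V/(bc),
\]
and suppose every plain pricing has welfare less than $\theta/2$.

When $j$ enters $K$, the quantity $\Lambda_C(C)$ is multiplied by at most
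$1-v_j/\theta\le e^{-v_j/\theta}$. This quantity starts at $V$, never increases,
and is at least $\theta$ just before the last job enters $K$. That job has value
less than $\theta$. Hence every kernel satisfies
\[
\sum_{j\in K}v_j+\sum_{j\in C(K)}x_jv_j<\theta\big(2+\ln(V/\theta)\big)
=\theta\,(c/2+\ln c)\le V/b .
\]
Let $R$ be drawn from the distribution of Lemma~\ref{lem:soft}. Since
$\rho\le2\alpha$, its expected value is at least $V/b$. But Lemma~\ref{lem:loo},
with $c_j=v_j$ and $g_j\equiv v_j$, shows that this expectation is less than
$V/b$. So some plain pricing has welfare at least
$\theta/2=V/O(\alpha\log^22\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plain}(b)]
By Lemma~\ref{lem:bucket} we may take $w$, $r$, $D$, and $M$ as in
Section~\ref{sec:graphs}. The listings are the bundles of $\cH$, with
$w_\ell=w$. The plan for $C$ sends $(i,v)$ to a uniformly random member of
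$D(v)\cap C$, if there is one. Thus $\Lambda_C(C)=wM(C)$.

Let $h(a)=1+\frac12+\dots+\frac1a$, with $h(0)=0$, and let $H$ be the largest
value of $h(|D(v)|)$ over the possible valuations. Then $1\le H\le1+\ln N$, and
$H=1$ for single-minded buyers. Put
\[
\delta=\frac{r}{6\beta H\ln(enH)},\qquad k=\delta H\ln(enH),\qquad
\theta=\delta w,
\]
and suppose every plain pricing has welfare less than $\theta/2$.

We track the potential $P(C)=\sum_i\E\,h(|D(v_i)\cap C|)$, which satisfies
$M(C)\le P(C)\le H\cdot M(C)$. For integers $0\le a'\le a$ with $a\ge1$ we have
$h(a)-h(a-a')\ge a'/a$. So when a pivot $\ell$ enters $K$, the potential drops
by at least
\[
\frac{\Lambda_C(\Gamma(\ell))}{w}>\frac{M(C)}\delta\ge\frac{P(C)}{\delta H}.
\]
Suppose $K\ne\emptyset$. Then $\delta>1$, because pivots have $w<\theta$. The
potential starts at no more than $nH$, never increases, and is at least
$\delta>1$ just before the last pivot enters $K$. Therefore
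$|K|\le1+\delta H\ln(nH)\le k$.

Every container has $M(C)<\delta\le k$. Lemma~\ref{lem:union}, applied to the
containers, gives $r\le5k\beta<r$, a contradiction. So some plain pricing has
welfare at least $\delta w/2\ge\opt/O(\beta H\log^2N)$, which gives both claimed
ratios.
\end{proof}

\section{Lower Bounds}\label{sec:lb}

\subsection{Lower bound for general graphs}

The lower bound in Theorem~\ref{thm:graphs} is a direct consequence of the
following result. In a downward-closed prophet problem, elements with
independent values arrive online, and the accepted set must lie in a given
downward-closed family.

\begin{theorem}[Zhang~\cite{Zha26}]
For arbitrarily large $n$ there is a downward-closed prophet problem with $n$
elements, weighted Bernoulli values, and an adversarial arrival order, on which
every online algorithm has competitive ratio $\Omega(\log^2n/\log\log n)$.
\end{theorem}

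Take such a problem and discard the elements that are infeasible on their own.
Create vertex-disjoint edges, one for each minimal infeasible set $Q$, with
capacity $|Q|-1$. The path of buyer $i$ traverses the edges of all $Q\ni i$,
joined by private edges of capacity one, and contains at least one private edge.
A set of buyers can be served exactly when it is feasible. The lower bound thus
transfers to path preferences, which completes the proof of
Theorem~\ref{thm:graphs}.

\subsection{Lower bound for the reduction}

\begin{theorem}\label{thm:lb-log}
There are instances and fractional allocations $x$, with $\rho$ arbitrarily
large, for which every pricing has welfare
$O(\log\log\rho/\log\rho)\cdot\alg(x)$.
\end{theorem}

\begin{proof}
Take a complete $k$-ary tree of depth $k\ge2$. Each non-root node is a buyer of
value $1$ who is present with probability $1/k$. For every two nodes, neither an
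ancestor of the other, create one unit-supply item and put it in both bundles.
Then $x_j=1/k$ is a fractional allocation with $k^{k-1}\le\fval(x)\le k^k$.

All values are equal, so we may number the jobs level by level from the top. An
online algorithm walks down from the root, moving to a present child and serving
her if there is one, and moving to any child otherwise. It succeeds at each
level with probability $1-(k/(k+1))^k\ge1/2$. Thus $k/2\le\alg(x)\le k$, and
$k=\Theta(\log\rho/\log\log\rho)$.

Against a pricing, let the levels arrive from the bottom. After the first buyer
is served, only her ancestors can be served, and in expectation fewer than one
of them is present. The welfare is at most $2\le(4/k)\alg(x)$.
\end{proof}

\section{Deferred proofs}\label{sec:deferred}

\subsection{Proof of Lemma~\ref{lem:bucket}}

Let $Z=\sum_i\E\big[v_i(T)\,\mathbf 1\{v_i(T)>2\opt\}\big]$. Since
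$\E\max_iv_i(T)\le\opt$, with probability at least $1/2$ no buyer values $T$ at
$2\opt$ or more. If $v_i(T)>2\opt$ and every other buyer values $T$ below
$2\opt$, then $i$ buys $T$ in any arrival order. By independence, the pricing in
the statement has welfare at least $Z/2$. This settles the case $Z\ge\opt/4$.

Otherwise, split the optimal welfare according to the value each buyer receives.
Values above $2\opt$ contribute at most $Z<\opt/4$, and values up to $\opt/(4n)$
contribute at most $\opt/4$. The remaining values contribute at least $\opt/2$
and are covered by $\lceil\log_28n\rceil$ intervals of the form $(w,2w]$. Such
an interval contributes at most $2w\,r_w$, and the lemma follows.\qed

\subsection{Proof of Lemma~\ref{lem:union}}

Let $X_\cC$ be the number of buyers $i$ with $D(v_i)\cap\cC\ne\emptyset$. In an
allocation that gives value at least $w$ to as many buyers as possible, we may
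assume each such buyer $i$ receives a bundle from $D(v_i)$. These bundles form a
packable list. Hence $r\le k+\E\max_\cC X_\cC$, where the maximum is over the
given families.

Each $X_\cC$ is a sum of independent indicators with mean at most $\delta$. For
$z=\ln\ln N$ this gives $\E\,e^{zX_\cC}\le\exp(\delta(e^z-1))\le N^\delta$. By
Jensen's inequality,
\[
z\,\E\max_\cC X_\cC\le\ln\sum_\cC\E\,e^{zX_\cC}\le(3k+\delta)\ln N .
\]
Therefore $r\le k+(3k+\delta)\beta\le(4k+\delta)\beta$.\qed

\end{document}
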